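\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lm}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{df}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cA}{{\cal A}}

\begin{document}

\begin{center}
{\large\bf Birth of arbitrary dynamics with constant Jacobian in three-parameter unfoldings of homoclinic tangencies of 3D maps.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} Gonchenko, Ovsyannikov and Tatjer \cite{GOT14} showed that discrete Lorenz attractors appear in three-parameter unfoldings of a non-simple homoclinic tangency to a saddle with unit Jacobian. We prove, under the same hypotheses and with the same three parameters, that rescaled return maps approximate \emph{every} orientation-preserving diffeomorphism of $\R^3$ with constant Jacobian. The reason is that the three-dimensional H\'enon family already has this property. In particular, for saddles of both types $(2,1)$ and $(1,2)$, the unfolding produces any finite number of coexisting discrete Lorenz attractors, and it also produces uniformly hyperbolic strange attractors.

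\section*{Introduction}

We study which dynamics can be born from one homoclinic tangency of a three-dimensional diffeomorphism when only three parameters are varied. The starting point is the three-dimensional H\'enon map
\begin{equation}\label{H}
\bar x=y,\quad \bar y=z,\quad \bar z=M_1+Bx+M_2y-z^2,
\end{equation}
whose Jacobian is $B$. It was found in \cite{GOST05} that this map has a {\em discrete Lorenz attractor}. This means that, on an absorbing domain, some iterate of the map is $C^1$-close in suitable coordinates to a time shift of a flow with a Lorenz attractor. Such attractors are pseudohyperbolic and stay chaotic under all small perturbations \cite{TS08}. A computer-assisted proof of their existence in (\ref{H}) is given in \cite{CTZ18}. Further pseudohyperbolic attractors of (\ref{H}) are described in \cite{KKST}.

Map (\ref{H}) is the limit of rescaled first-return maps at several global bifurcations, which therefore produce discrete Lorenz attractors. These include tangencies to a saddle-focus \cite{GMO06} and to a resonant saddle \cite{GO17}, nontransverse heteroclinic cycles \cite{GST09}, and non-simple tangencies to a saddle \cite{GOT14}; see \cite{Ov21} for a systematic list. If the unstable manifold is two-dimensional, the limit is the inverse of (\ref{H}), which is linearly conjugate to
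\begin{equation}\label{Hinv}
\bar x=y,\quad \bar y=z,\quad \bar z=\hat M_1+\hat Bx+\hat M_2z-y^2 .
\end{equation}
The existence of robust strange attractors in (\ref{Hinv}) was left open in \cite{GOT14}. A heuristic argument for it appears in \cite{GMO06}, and Ovsyannikov \cite{Ov21} obtained discrete Lorenz attractors in (\ref{Hinv}) from a numerical study of an orbit of period six. In all these works the attractor comes from a local bifurcation of codimension three.

Far more is known to happen when arbitrary perturbations are allowed. There are then {\em universal} maps, whose rescaled iterates approximate all maps of a large class. See \cite{BD03} for the $C^1$ topology, \cite{GTS07,T15} for surfaces, and \cite{MT26} for one- and two-dimensional universal dynamics on manifolds of higher dimension. The smooth constructions use tangencies of arbitrarily high order, so the number of parameters they need is unbounded; see the discussion in \cite{GM26}. We show that three parameters suffice to obtain all three-dimensional dynamics with constant positive Jacobian.

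\medskip
As in \cite{GOT14}, let $f_0$ be an orientation-preserving $C^r$-diffeomorphism in dimension three, $r\ge3$, such that:

A) there is a fixed point $O$ with real multipliers $0<|\lambda_2|<|\lambda_1|<1<|\gamma|$;

B) $\lambda_1\lambda_2\gamma=1$;

C) $W^u(O)$ and $W^s(O)$ are quadratically tangent along an orbit $\Gamma_0$;

D) the tangency is non-simple, that is, along $\Gamma_0$ the extended unstable manifold is not transverse to the strong stable foliation, and it belongs to one of the two nondegenerate cases of \cite{GOT14}.

Let $f_\mu$, $\mu\in\R^3$, be any unfolding of the kind considered in \cite{GOT14}. Thus $\mu_1$ splits the tangency, $\mu_2$ unfolds D, and $\mu_3=1-\lambda_1\lambda_2\gamma$. Denote by $\cJ$ the group of all $C^\infty$-diffeomorphisms of $\R^3$ whose Jacobian is a positive constant.

\medskip
{\bf Main Theorem.} {\em Let $G\in\cJ$, let $D\subset\R^3$ be a closed ball, and let $\varepsilon>0$. There are open sets $\delta_k$ of parameters, tending to $\mu=0$ as $k\to\infty$, integers $n_k\geq1$, and local coordinate charts $\Psi_k$, such that
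$$
\|\Psi_k^{-1}\circ f_\mu^{n_k}\circ\Psi_k-G\|_{C^{r-1}(D)}<\varepsilon\qquad\mbox{for all }\mu\in\delta_k .
$$
The same holds for the family $f_\mu^{-1}$, that is, for a saddle of type $(1,2)$.}

\medskip
We derive this from a statement about quadratic maps.

\begin{theorem}\label{thH}
For every $r$, each $G\in\cJ$ can be $C^r$-approximated on any ball by iterates of maps {\rm(\ref{H})} with $B>0$, written in suitable local coordinates. The same is true with $B<0$, and for the maps {\rm(\ref{Hinv})} with either sign of $\hat B$.
\end{theorem}

{\bf Corollary.} {\em For every $p\ge1$, each of the families $f_\mu$, $f_\mu^{-1}$, {\rm(\ref{H})} and {\rm(\ref{Hinv})} has open sets of parameters with at least $p$ coexisting discrete Lorenz attractors. Each also has open sets with a uniformly hyperbolic strange attractor. For $f_\mu^{\pm1}$ these sets accumulate at $\mu=0$.}

\medskip
Theorem~\ref{thH} applies in the same way to all the other bifurcations listed above.

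In the Main Theorem, the hypothesis on the Jacobian of $G$ cannot be dropped, and $\mu$ cannot be made independent of $G$. Indeed, conditions A--D allow every $f_\mu$ to have constant Jacobian: take a linear map near $O$ and a H\'enon-like map along $\Gamma_0$. Such an $f_\mu$ never has both a sink and a source.

The proof consists of infinitely many successive rescalings, each of which increases the number of parameters. Near a saddle-focus with $2m-2$ independent tangencies we use $2m$ parameters to obtain all compositions of $m$ H\'enon maps. These compositions have $3m$ parameters. The extra $m$ come from the choice of the integer passage times near the saddle-focus. The family of compositions has, in turn, a saddle-focus with $2m$ independent tangencies, so we can pass from $m$ to $m+1$. The first step, from three parameters to four, needs a separate rescaling.

The idea of looking for a saddle-focus tangency inside the H\'enon family is taken from the heuristic argument in \cite{GMO06}. The creation of secondary tangencies by varying moduli is due to Gonchenko, Shilnikov and Turaev, see \cite{GTS07}. The route to universality through compositions of H\'enon-like maps is Turaev's \cite{T15}.

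Section~\ref{s1} contains the definitions. In Section~\ref{s2} we state the two main lemmas and deduce the theorems. The lemmas are proved in Sections~\ref{s3} and~\ref{s4}.

\section{Setting and main definitions}\label{s1}

Conditions A--D are used only through the Rescaling Lemma of \cite{GOT14}, in the following form.

\medskip
(R) {\em For every map $H$ of the form {\rm(\ref{H})} with $B>0$ there are parameter values $\mu^{(k)}\to0$ for which the first-return maps of $f_{\mu^{(k)}}$ near $\Gamma_0$, in suitable coordinates, converge to $H$ in $C^{r-1}$ on every ball.}

\medskip
The rest of the argument concerns $C^\infty$ maps of $\R^3$. We fix an arbitrary integer $r\ge3$.

\begin{df}
{\rm A map $G$ of $\R^3$ is a \textsf{rescaling limit} of a family $\cF$ if the following holds. For every closed ball $D$ and every $\varepsilon>0$ there are $F\in\cF$, $n\ge1$ and a $C^r$-embedding $\Psi$ of a ball containing $D$, such that $\Psi^{-1}F^n\Psi$ is defined on $D$ and is $\varepsilon$-close to $G$ in $C^r(D)$. The set of rescaling limits is denoted by $\cL(\cF)$.}
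\end{df}

The set $\cL(\cF)$ is closed under smooth conjugacy and under $C^r$ convergence on compact sets. A fixed iterate of a map on a ball depends continuously on the restriction of the map to a larger ball. Therefore
\begin{equation}\label{trans}
\cF'\subset\cL(\cF)\quad\Longrightarrow\quad\cL(\cF')\subset\cL(\cF).
\end{equation}

Let $F_\nu\in\cJ$ be a smooth finite-parameter family with a saddle-focus fixed point $P$. Its multipliers are $\lambda\exp(\pm i\varphi)$ and $\gamma$, where $0<\lambda<1<\gamma$, and the Jacobian of $F_\nu$ is $J=\lambda^2\gamma$. Let $T_0$ be the restriction of $F_\nu$ to a small neighbourhood of $P$. By \cite{GST08} (see also \cite{GMO06}), there are coordinates $(x,y)\in\R^2\times\R$, of any prescribed finite smoothness, with these properties. We have $W^s_{loc}=\{y=0\}$ and $W^u_{loc}=\{x=0\}$, the map $T_0$ is linear on both manifolds, and $T_0^k(x_0,y_0)=(x_k,y_k)$ is equivalent to
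\begin{equation}\label{cross}
x_k=\lambda^k\big(R_{k\varphi}x_0+\xi_k(x_0,y_k,\nu)\big),\qquad
y_0=\gamma^{-k}\big(y_k+\eta_k(x_0,y_k,\nu)\big).
\end{equation}
Here $R_\omega$ is the rotation by $\omega$. The functions $\xi_k,\eta_k$ tend to zero exponentially, together with their derivatives in all arguments up to any order fixed beforehand. The function $y$ extends to a linearizing coordinate on the whole curve $W^u(P)$.

A {\em global map} along a homoclinic orbit is an iterate $T$ of $F_\nu$ that takes a neighbourhood of a point $(0,y^-)$ of the orbit to a neighbourhood of a point $(x^+,0)$. We write
$$
DT(0,y^-)=\begin{pmatrix}a&b\\ c&e\end{pmatrix},
$$
where $a$ is a $2\times2$ matrix, $b$ is a column and $c$ is a row. The orbit is transverse if $e\ne0$. In that case we put $A=a-bc/e$, so that $e\det A=\det DT$.

If the orbit is a quadratic tangency, we call $T$ a {\em fold}. For nearby $\nu$ we can then choose $y^-(\nu)$ so that, with $t=y-y^-$,
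\begin{equation}\label{fold}
\bar x=x^++ax+bt+qt^2+\dots,\qquad \bar y=\mu+cx+dt^2+\dots,\qquad d\ne0 .
\end{equation}
The dots stand for $O(|x|^2+|x||t|+|t|^3)$. The function $\mu(\nu)$ is the {\em splitting parameter}. At the tangency, its differential is independent of the choices made, up to a nonzero factor. Since $DT$ is invertible,
\begin{equation}\label{inv}
b\ne0,\qquad c\neq0,\qquad \det(b,av)\ne0\quad\mbox{for } 0\ne v\in\ker c .
\end{equation}

\begin{df}
{\rm The family has \textsf{rank} $N$ if at some $\nu=\nu^*$ the following hold:
\begin{itemize}
\item $J=1$ and $\varphi/\pi$ is irrational;
\item $P$ has a transverse homoclinic orbit;
\item $P$ has $N$ orbits of quadratic tangency whose splitting parameters $\mu_1,\dots,\mu_N$, together with $\varphi$ and $J$, have linearly independent differentials.
\end{itemize}}
\end{df}

\section{Rescaling limits and proof of the theorems}\label{s2}

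Let $\cH_m$ be the family of compositions of $m$ maps (\ref{H}), with independent parameters and positive total Jacobian. Let $\cQ$ be the family
$$
\bar x=y,\quad\bar y=z,\quad \bar z=M_1+Bx+M_2y-z^2+\kappa y^2,\qquad B>0,\ \kappa\ne0 .
$$

\begin{lm}{\em(}\textsc{Rescaling Lemma}{\em)}.\label{L1}

{\rm1)} If $\cF$ has rank $2m-2$, where $m\ge2$, then $\cH_m\subset\cL(\cF)$.

{\rm2)} If $\cF$ has rank $1$, then $\cQ\subset\cL(\cF)$.
\end{lm}

\begin{lm}\label{L2}
{\rm1)} The family of second iterates of {\rm(\ref{H})} has rank $1$, both at a point with $B=1$ and at a point with $B=-1$.

{\rm2)} The family $\cQ$ has rank $2$, and $\cH_m$ has rank $2m$ for every $m\ge2$.
\end{lm}

We also need an approximation result.

\begin{lm}\label{L3}
$\cJ\subset\cL\big(\bigcup_{m\ge2}\cH_m\big)$.
\end{lm}

{\em Proof.} Let $\cal G$ be the set of all compositions of maps
$$
(x,y,z)\mapsto(y,\,z,\,M+Bx+by+az+qz^2),\qquad B\ne0 .
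$$
If $q\neq0$ in every factor, then completing the squares and scaling the variables conjugates the composition to a composition of maps (\ref{H}). Factors with $q=0$ are limits of such factors. So it is enough to approximate each $G\in\cJ$ by elements of $\cal G$.

The set $\cal G$ contains the cyclic permutation of the coordinates. Hence it contains all elementary affine maps, and so all invertible affine maps. It also contains the shear $x\mapsto x+z^2$.

It follows that $\cal G$ contains every polynomial shear $x\mapsto x+g(y,z)$. This is Derksen's theorem, see \cite{E00}, and we recall the argument. The admissible $g$ form a linear space $V$, invariant under $GL(2,\R)$, that contains all polynomials of degree at most two. If $y^k\in V$, then conjugation by $y\mapsto y+sz^2$ gives $(y+sz^2)^k\in V$ for all $s$. Hence $y^{k-1}z^2\in V$. Since $GL(2,\R)$ acts irreducibly on forms of degree $k+1$, all these forms lie in $V$.

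Turaev \cite[Lemma 2 of the arXiv version]{T15} proved that every volume- and orientation-preserving diffeomorphism of $\R^3$ can be $C^r$-approximated on any compact set by compositions of maps $(x,y,z)\mapsto(y,z,x+g(y,z))$ with polynomial $g$. Every $G\in\cJ$ is such a diffeomorphism composed with a homothety. \hfill$\Box$

\medskip
{\em Proof of Theorem~\ref{thH}.} Let $\cF$ be the family (\ref{H}) with a fixed sign of $B$. Lemmas~\ref{L1} and~\ref{L2} give
$$
\cQ\subset\cL(\cF),\qquad\cH_2\subset\cL(\cQ),\qquad\cH_{m+1}\subset\cL(\cH_m)\quad(m\ge2).
$$
By (\ref{trans}) and Lemma~\ref{L3}, $\cJ\subset\cL(\cF)$. For (\ref{Hinv}), approximate $G^{-1}$ on a large ball and take inverses. \hfill$\Box$

\medskip
{\em Proof of the Main Theorem.} By Theorem~\ref{thH}, there is a map $H$ of the form (\ref{H}) with $B>0$ such that $\Psi^{-1}H^n\Psi$ is $\varepsilon/2$-close to $G$ on $D$ for some $n$ and $\Psi$. Replace $H$ by the rescaled first-return maps given by (R). For large $k$ we get the required inequality at $\mu^{(k)}$, and by continuity on a neighbourhood $\delta_k$ of $\mu^{(k)}$. For $f_\mu^{-1}$, apply this to $G^{-1}$ on a large ball. \hfill$\Box$

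\medskip
{\em Proof of the Corollary.} The Lorenz system has a robust Lorenz attractor at the classical parameter values \cite{Tu02}. Take $p$ copies of it with different Rayleigh numbers close to $28$. Translate them so that their absorbing domains lie in disjoint closed balls.

All the copies have the same constant divergence $-3\varrho$. So each has the form $-\varrho\,{\bf x}+{\rm curl}\,{\bf a}_i$. Cut off ${\bf a}_i$ outside the $i$th ball and add the potentials. This gives a complete vector field with divergence $-3\varrho$ and $p$ Lorenz attractors.

Let $G\in\cJ$ be a short time shift of this field. Every map $C^1$-close to $G$ has $p$ discrete Lorenz attractors. Each contains one fixed point, and these points have different multipliers. Hence the attractors are not images of one another under the original map.

For the last claim, let $\Pi$ be a diffeomorphism of the plane with a Plykin attractor \cite{P74}. For small $\varrho>0$, the map $G(u,z)=(\Pi(u),\varrho z/\det D\Pi(u))$ belongs to $\cJ$ and has a hyperbolic strange attractor, which persists under perturbation. \hfill$\Box$

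\section{Proof of Lemma~\ref{L1}}\label{s3}

\subsection{Preparation of the return map}\label{prep}

Let $T_1,\dots,T_N$ be the folds. Let $\Gamma$ be the transverse orbit, with global map $T_\Gamma$ and data $x^+_\Gamma$, $y^-_\Gamma$, $A_\Gamma$. We take $\mu_1,\dots,\mu_N,\varphi,J$ as parameters and freeze any others. For a large integer $K$ put
$$
\varphi=\varphi^*+\sigma/K,\qquad J=\exp(\zeta/K),
$$
where $\varphi^*=\varphi(\nu^*)$ and $\sigma,\zeta$ are bounded. Then $\gamma^{-K}\asymp\lambda^{2K}$. Unless stated otherwise, all estimates refer to $K\to\infty$.

A {\em run} is an iterate $T_0^k$, $k=k(K)$, such that $k/K$ has a positive limit and $k\varphi^*$ has a limit $\omega$ modulo $2\pi$. We call $\omega$ the {\em angle} of the run. Then $R_{k\varphi}$ tends to the rotation by $\omega+\sigma\lim k/K$. Since $\varphi^*/\pi$ is irrational, we can choose a sequence of values of $K$, and finitely many integers $k(K)$, with any prescribed limits of $K\varphi^*$, $k/K$ and $k\varphi^*$.

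\medskip
{\em Passages.} A {\em passage} is a composition $T_0^{k_\ell}T_{(\ell-1)}\cdots T_{(1)}T_0^{k_1}$, $\ell\ge2$, of runs and of global maps along transverse orbits. Its {\em length} is $k=k_1+\dots+k_\ell$. Let $(x_0,y_0)$ and $(x_1,y_1)$ be its initial and final points. Then $(x_1,y_0)$ is a function of $(x_0,y_1)$, and
\begin{equation}\label{P1}
x_1=\lambda^{k_\ell}\big(R_{k_\ell\varphi}x^+_{(\ell-1)}+o(1)\big),\qquad y_0=\gamma^{-k_1}\big(y^-_{(1)}+o(1)\big),
\end{equation}
\begin{equation}\label{P2}
\frac{\partial x_1}{\partial x_0}=\lambda^k\big(R_{k_\ell\varphi}A_{(\ell-1)}\cdots A_{(1)}R_{k_1\varphi}+o(1)\big),\qquad
\frac{\partial y_0}{\partial y_1}=\frac{\gamma^{-k}(1+o(1))}{e_{(1)}\cdots e_{(\ell-1)}} .
\end{equation}
Here $o(1)$ is meant in $C^r$ with respect to $(x_0,y_1)$.

To see this, note that a transverse global map has a cross form $(x,\bar y)\mapsto(\bar x,y)$, with $\partial\bar x/\partial x=A$ and $\partial y/\partial\bar y=1/e$ at $(x,\bar y)=0$. Together with (\ref{cross}), these forms give a contraction for the intermediate points. The coordinates $(x,\bar y)$ of these points tend to zero with their derivatives, and (\ref{P1}) follows. Next, if a cross form $(X,Y)$ is followed by $(X',Y')$, the diagonal derivatives of the composition are
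$$
X'_x(I-X_yY'_x)^{-1}X_x\qquad\mbox{and}\qquad Y_y(1-Y'_xX_y)^{-1}Y'_y .
$$
At every junction one of $X_y$, $Y'_x$ is $o(1)$. This gives (\ref{P2}).

\medskip
{\em The cycle.} Our return maps consist of $m$ {\em visits} to folds, numbered modulo $m$, and $m$ passages. Passage $n$ leads from visit $n$ to visit $n+1$. For $1\le n\le m-1$, visit $n$ uses the fold $T_n$, and the two runs adjacent to it are longer than $K/4$. Visit $0$ uses $T_1$ again, and always occurs within the word
\begin{equation}\label{word}
T_\Gamma\,T_0^{\,j+j_0}\;T_1\;T_0^{\,2j}\,T_\Gamma,\qquad j/K\to\rho,\quad j\varphi^*\to\psi .
\end{equation}
Here $\rho\in(0,1/10)$ is a small constant and $j_0$ is a fixed integer.

Choose small numbers $t_n$, and let the $y$-coordinate at the entrance of visit $n$ be $y^-+t_n$, where $y^-$ refers to the fold used. By the contraction principle, there is a unique choice of orbit segments along the passages for which the $x$-coordinates match at every visit. Let $\Delta_n$ be the remaining mismatch of the $y$-coordinates at the exit of visit $n$.

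Move the origins to the ends of these segments. Then subtract $(\partial x_1/\partial y_1)y_1$ from $x_1$, and $(\partial y_0/\partial x_0)x_0$ from $y_0$, with the derivatives taken at the origin. Passage $n$ becomes
\begin{equation}\label{pass}
x_1=\cA_nx_0+N_1,\qquad y_0=y_1/U_n+N_2,
\end{equation}
where $\cA_n$ and $1/U_n$ are the derivatives (\ref{P2}). By (\ref{P1}) and (\ref{P2}), the Taylor remainders satisfy
\begin{equation}\label{rem}
\begin{array}{l}
N_1=o(\lambda^k)\,|x_0|(|x_0|+|y_1|)+o(1)\,y_1^2,\\[2pt]
N_2=o(\gamma^{-k})\,|y_1|(|x_0|+|y_1|)+o(1)\,|x_0|^2 .
\end{array}
\end{equation}
After $x_0$ and $y_1$ are scaled by small factors, these bounds hold in the $C^r$ norm of the scaled variables. All remainders below are understood in this sense.

Visit $n$ becomes
\begin{equation}\label{visit}
\bar x=a_nx+b_ny+q_ny^2+\dots,\qquad \bar y=\Delta_n+c_nx+e_ny+d_ny^2+\dots
\end{equation}
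If $t_n\to0$, the coefficients $a_n,b_n,c_n,d_n,q_n$ differ by $o(1)$ from those of the fold. We use the same letters for their limits. From (\ref{fold}), (\ref{P1}) and $\lambda^{2j}=J^j\gamma^{-j}$ we get
$$
\begin{array}{l}
e_n=2d_nt_n+o(t_n)+O(\gamma^{-j}),\\[2pt]
\Delta_n=\mu_n+O(t_n^2)+o(\gamma^{-j})\qquad(1\le n\le m-1),\\[2pt]
\Delta_0=\mu_1+\gamma^{-j}\big(J^jc_0R_{2j\varphi}x_\Gamma^+-\gamma^{-j_0}y_\Gamma^-\big)+O(t_0^2)+o(\gamma^{-j}).
\end{array}
$$

We shall require $e_n$ and $\Delta_n$ to equal certain continuous functions of the unknowns, all of size $o(\gamma^{-j})$. Put $t_n=\gamma^{-3j/4}\hat t_n$, and $\mu_n=\gamma^{-j}\hat\mu_n$ for $n\le m-1$. After division by these factors, the requirements converge to a system equivalent to $\hat t=0$, $\hat\mu=0$ and
\begin{equation}\label{zeta}
\exp(\rho\zeta)\,c_0R_{2\psi+2\rho\sigma}\,x_\Gamma^+=\gamma^{-j_0}y_\Gamma^- .
\end{equation}
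Let $\zeta^*$ be any real number. If $j_0$ is large, then (\ref{zeta}) with $\sigma=0$ and $\zeta=\zeta^*$ has a simple root $\psi$, and its derivative in $\zeta$ is nonzero. Thus $J$ does two jobs. Its exact value removes the mismatch at visit $0$, while the limit of $J^K$ is still at our disposal.

We use the following consequence of degree theory. If continuous maps converge uniformly to a smooth map near a nondegenerate zero, then they have zeros converging to that zero. So it suffices to find nondegenerate solutions of the limit equations.

\subsection{Proof of item 1 of Lemma~\ref{L1}}\label{item1}

After a scaling of the first coordinate, every element of $\cH_m$ is a composition of maps
\begin{equation}\label{target}
\bar X=B_nY,\qquad\bar Y=Z,\qquad\bar Z=M_n+X+M_n'Y-Z^2,\qquad n=0,\dots,m-1,
\end{equation}
with $\prod B_n>0$. Fix such a composition, and define $\zeta^*$ by $\exp(m\zeta^*)=\prod B_n$.

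We split the remaining folds $T_m,\dots,T_{2m-2}$. For small $w=(w_1,\dots,w_{m-1})$, the implicit function theorem gives values of $\mu_m,\dots,\mu_{2m-2}$ at which $T_{m-1+n}$ has a homoclinic orbit $\Gamma_n$ with entry $e=w_n$. We use $w$ in place of these parameters. The other entries $a'_n,b'_n,c'_n$ of the derivative along $\Gamma_n$ are smooth in $w$, and $\partial\nu/\partial w=0$ at $w=0$. The numbers $w_n$ will stay near small positive constants as $K\to\infty$, so the orbits $\Gamma_n$ are uniformly transverse.

The passages are as follows.
\begin{itemize}
\item Passage $0$ is $T_0^{k_0}T_\Gamma T_0^{j+j_0}$. It has length $K$.
\item Passage $n\ge1$ is $T_0^{k_n}T_{\Gamma_n}T_0^{i_n}$, followed by $T_0^{2j}T_\Gamma$ if $n=m-1$. It has length $K+p_n$, where $p_n$ is a fixed integer, and $i_n/K\to1/2$.
\end{itemize}

{\em Step 1: rescaling.} Put
$$
L_n=|\cA_nb_n|,\qquad f_{n+1}=\cA_nb_n/L_n,\qquad \tau_n=c_{n+1}\cA_nb_n .
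$$
Let $s_n$ be the unique nonzero $m$-periodic solution of $s_{n+1}=-d_nU_ns_n^2$. Then $L_n\asymp\lambda^K$ and $|s_n|\asymp\gamma^{-K}$. Suppose that
\begin{equation}\label{tune}
e_n=0,\qquad\Delta_n=-M_nd_ns_n^2,\qquad\tau_{n-1}=-M'_nd_ns_n^2/s_{n-1}.
\end{equation}
Then $c_nf_n\to0$. So $c_nf_n^\perp$ is bounded away from zero, where $f^\perp=R_{\pi/2}f$. At the entrance of visit $n$ we substitute
\begin{equation}\label{scale}
x=L_{n-1}s_{n-1}\,Yf_n-\frac{d_ns_n^2}{c_nf_n^\perp}\,Xf_n^\perp,\qquad y=s_nZ .
\end{equation}
Formula (\ref{visit}) gives
$$
\begin{array}{l}
\bar x=s_nZ\,b_n+L_{n-1}s_{n-1}Y\,a_nf_n+O(s_n^2),\\[2pt]
\bar y=-d_ns_n^2\big(M_n+X+M_n'Y-Z^2+o(1)\big).
\end{array}
$$
Now apply (\ref{pass}). We have $\cA_n\to0$ and $N_1,N_2=o(s_n^2)$. Also, for every vector $v$, the $f_{n+1}^\perp$-component of $\cA_nv$ equals $\det\cA_n\det(b_n,v)/L_n$. Therefore visit $n$ followed by passage $n$ differs by $o(1)$, in $C^r$ on any ball, from the map (\ref{target}) with $B_n$ replaced by
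\begin{equation}\label{Bhat}
\hat B_n=C_n\frac{L_{n-1}}{L_n}\,\frac{s_{n-1}s_n^2}{s_{n+1}^3},\qquad
C_n=\frac{d_n}{d_{n+1}}\,(c_{n+1}f_{n+1}^\perp)\det(b_n,a_nf_n)\,U_n\det\cA_n .
\end{equation}

The whole cycle is an iterate of $F_\nu$ of order $mK+O(1)$. The Jacobian of the coordinate change is constant up to a factor $1+o(1)$. Hence
\begin{equation}\label{prod}
\prod\hat B_n=\exp(m\zeta)+o(1).
\end{equation}
It remains to solve (\ref{tune}) with $\zeta\to\zeta^*$, and to make each $\hat B_n$ close to $B_n$.

\medskip
{\em Step 2: solving {\rm(\ref{tune})}.} Let $\omega_0$, $\omega_n$, $\omega_n'$ be the angles of the runs $k_0$, $i_n$, $k_n$, respectively. Together with $\psi$ they can be chosen freely, subject only to
\begin{equation}\label{ang}
\omega_n+\omega_n'=\omega_0+\psi+(j_0+p_n)\varphi^*\pmod{2\pi},\qquad 1\le n\le m-1,
\end{equation}
where $2\psi$ is added to the left side for $n=m-1$.

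The prescribed values of $\tau_n$ are $o(\lambda^K)$. By (\ref{P2}), the equations for $\tau_n$ converge, after division by nonzero factors, to $E_0=\dots=E_{m-1}=0$. At $\sigma=0$,
$$
E_0=c_1R_{\omega_0}A_\Gamma R_{\psi+j_0\varphi^*}b_0,\qquad
E_n=w_n\,g_na'_nv_n-(g_nb'_n)(c'_nv_n).
$$
Here $v_n=R_{\omega_n}b_n$ and $g_n=c_{n+1}R_{\omega'_n}$, except that $g_{m-1}=c_0R_{2\psi}A_\Gamma R_{\omega'_{m-1}}$. For $\sigma\ne0$ the angles are shifted as described in Section~\ref{prep}. All these expressions are smooth at $w=0$.

We first choose {\em reference angles}, at $w=0$, $\sigma=0$, $\zeta=\zeta^*$.
\begin{itemize}
\item Take for $\psi$ a simple root of (\ref{zeta}).
\item Take for $\omega_0$ a root of $E_0$. It is simple. The derivative $\partial_\sigma E_0=(1-\rho)\partial_{\omega_0}E_0+\rho\,\partial_\psi E_0$ is nonzero if $\rho$ is small. How small depends only on $A_\Gamma$.
\item Take $\omega_n$ such that $c'_nv_n=0$. Then $E_n=0$.
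\item Take $\omega_n'$ such that $g_nb'_n\ne0$ and
$$
\partial_{w_n}E_n=g_n\big(a'_nv_n-b'_n\,(\partial_{w_n}c'_n)v_n\big)\ne0 .
$$
This is possible because $a'_nv_n$ and $b'_n$ are independent, by (\ref{inv}).
\end{itemize}
All other derivatives of (\ref{zeta}) and of $E_0,\dots,E_{m-1}$ with respect to $w$ vanish at this point, and $\zeta$ occurs only in (\ref{zeta}). So the Jacobian matrix of these equations in $(\zeta,\sigma,w)$ is nondegenerate. It remains so for all small $w$ and all nearby angles.

Now take any small $w$ with $w_n>0$. Take any integers $p_n$ for which the reference angles satisfy (\ref{ang}) up to a small error. We correct the angles slightly, so that (\ref{ang}) and all the limit equations hold exactly at $\sigma=0$, $\zeta=\zeta^*$ and this $w$. First solve (\ref{zeta}) for $\psi$, and then $E_0=0$ for $\omega_0$. Next eliminate $\omega'_n$ by (\ref{ang}) and solve $E_n=0$ for $\omega_n$. The last step is possible because $\partial_{\omega_n}E_n\ne0$ and $\partial_{\omega'_n}E_n=0$ at the reference point.

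The solution obtained is nondegenerate. Hence (\ref{tune}) has exact solutions for all large $K$ in the chosen sequence, and they converge to it.

\medskip
{\em Step 3: choice of $w_n$ and $p_n$.} Put $w_0=1$ and $p_0=0$. In this step $o(1)$ refers to the limit in which first $K\to\infty$, and then $w$ and the error in (\ref{ang}) tend to zero. The equation $E_n=0$ gives
$$
(a'_n-b'_nc'_n/w_n)v_n=a'_nv_n-b'_n\,\frac{g_na'_nv_n}{g_nb'_n},
$$
and this vector has a finite nonzero limit. So, by (\ref{P2}),
$$
\begin{array}{l}
\ln L_n=-\frac12(K+p_n)\ln\gamma+{\rm const}+o(1),\\[2pt]
\ln|U_n|=(K+p_n)\ln\gamma+\ln w_n+{\rm const}+o(1).
\end{array}
$$
The constants depend on $n$, but not on $p$ or $w$. Since $e\det A=\det DT$, each $C_n$ also has a finite nonzero limit.

The signs of the $\hat B_n$ are thus determined by the reference angles. Adding $\pi$ to the reference angle $\omega_n'$ reverses $f_{n+1}$. It therefore changes the signs of $\hat B_n$ and $\hat B_{n+1}$, and of no others. Both $\prod\hat B_n$ and $\prod B_n$ are positive, so we can make all the signs correct.

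For the absolute values we work in $\R^m$ modulo constant vectors. Let $S$ be the cyclic shift, $(Su)_n=u_{n+1}$. Its eigenvalues on this quotient are roots of unity different from $1$. Hence $S^{-1}-1$, $S-2$, $1+3S$ and $4+5S$ are invertible. Up to fixed vectors and $o(1)$, the definition of $s_n$ and formula (\ref{Bhat}) give
$$
(S-2)\ln|s|=\ln|U|,\qquad \ln|\hat B|=(S^{-1}-1)\big(\ln L+(1+3S)\ln|s|\big).
$$
Consequently $\ln|\hat B|=\ln|B|+o(1)$ in the quotient, provided that
\begin{equation}\label{lin}
(4+5S)\,p\ln\gamma+2(1+3S)\ln w=V
\end{equation}
for a certain fixed vector $V$.

Fix the error allowed in (\ref{ang}), and take a small $\varepsilon>0$. Solve (\ref{lin}) for real $p_n$, with $\gamma=\gamma(\nu^*)$ and $w_1=\dots=w_{m-1}=\varepsilon$. Replace the $p_n$ by integers that satisfy (\ref{ang}) within the allowed error. Since $\varphi^*/\pi$ is irrational, this changes them by amounts bounded independently of $\varepsilon$. Then solve (\ref{lin}) for $w$.

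We obtain $w_n\asymp\varepsilon$ and $p_n=O(|\ln\varepsilon|)$. Since $\gamma=\gamma(\nu^*)+O(\varepsilon^2)$, the use of $\gamma(\nu^*)$ in (\ref{lin}) causes an error $o(1)$. Thus the $\hat B_n$ are as close as we wish to the $B_n$, up to a common positive factor. By (\ref{prod}) this factor is close to $1$. Item 1 is proved.

\subsection{Proof of item 2 of Lemma~\ref{L1}}

We use the cycle of Section~\ref{prep} with two visits, both to the single fold $T_1$. Passage $0$ is $T_0^{k_0}T_\Gamma T_0^{j+j_0}$, of length $7K+p_0$ with $p_0$ fixed. Passage $1$ is $T_0^{2j}T_\Gamma T_0^{k_1}$, of length $4K$.

Put $h=\lambda^K$. Both singular values of $\cA_0$ are of order $h^7$, and both singular values of $\cA_1$ are of order $h^4$. Also $|U_0|\asymp h^{-14}$ and $|U_1|\asymp h^{-8}$. At visit $1$ we require
\begin{equation}\label{slope}
\Delta_1=0,\qquad e_1=wh^9,
\end{equation}
where $w>0$ is a constant.

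Let $v=\cA_0b_0$, and let $\hat v$ be the limit of $v/|v|$. In terms of the coefficients (\ref{fold}) of $T_1$, we also require
\begin{equation}\label{gen}
c\hat v\ne0,\qquad\det\big(b,\,(c\hat v)q-d\,a\hat v\big)\ne0 .
\end{equation}
Both expressions are nonzero linear functions of $\hat v$, by (\ref{inv}). Whatever the angles of $K$ and $j$, the choice of $p_0$ gives a dense set of directions $\hat v$. So (\ref{gen}) can be satisfied.

\medskip
{\em The linear part.} We treat passage $0$, visit $1$ and passage $1$ together as a single passage. Its linear part has the cross form
$$
x_1=\cA x_0+\frac{\cA_1b_1}{e_1U_1}\,y_1,\qquad y_0=\frac{y_1}{U}-\frac{c_1\cA_0}{e_1U_0}\,x_0,
$$
where $\cA=\cA_1(a_1-b_1c_1/e_1)\cA_0$ and $U=U_0e_1U_1$. The off-diagonal coefficients are $O(h^3)$ and $O(h^{12})$. We remove them by shears as before. This changes the coefficients of visit $0$ by $O(h^3)=o(\gamma^{-j})$.

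Define $L$, $f$, $\tau$ and $s=-1/(d_0U)$ as in Step 1 above, now for a cycle with one visit. Then
$$
\|\cA\|=O(h^2),\qquad L\asymp h^2,\qquad |s|\asymp h^{13}.
$$
Impose (\ref{tune}) at visit $0$, with given numbers $M_0$ and $M_0'$. Let $\omega$ be the angle of the run $k_1$. It can be prescribed freely through the limit of $K\varphi^*$. Multiplied by $e_1/h^{11}$, the equation for $\tau$ converges, up to a nonzero factor, to
$$
c\,R_{2\psi+2\rho\sigma}\,A_\Gamma\,R_{\omega+(4-2\rho)\sigma}\,b=0 .
$$
Choose $\psi$ from (\ref{zeta}), and then $\omega$ from this equation, both at $\sigma=0$ and $\zeta=\zeta^*$. For small $\rho$ the solution is nondegenerate in $(\sigma,\zeta)$. So (\ref{tune}) and (\ref{slope}) can be solved exactly, with $\sigma\to0$ and $\zeta\to\zeta^*$.

\medskip
{\em The nonlinear part.} After the substitution (\ref{scale}), the arguments of the combined passage are $x_0=sZb_0+o(s)$ and $y_1=O(s)$. Let $y$ be the coordinate at the entrance of visit $1$. We look for $y=O(h^{11})$.

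By (\ref{rem}), the remainders of passage $0$ are then $N_1=o(h^{22})$ and $N_2=o(h^{26})$. Those of passage $1$ are $N_1=o(h^{26})$ and $N_2=o(h^{22})$. At the exit of visit $1$ we therefore have
$$
\bar x=a_1\cA_0x_0+b_1y+n_x,\qquad y_1/U_1=c_1\cA_0x_0+e_1y+n_y,
$$
where $n_x=qy^2+o(h^{22})$ and $n_y=dy^2+o(h^{22})$. Divide the second equation by $h^{20}$ and apply the implicit function theorem to $y/h^{11}$. This gives
$$
y=-(c_1v)\,sZ/e_1+o(h^{11}).
$$
The remainders of the combined passage are
$$
N_1=\cA_1(n_x-b_1n_y/e_1)+o(h^{26}),\qquad N_2=-\frac{n_y}{e_1U_0}+o(h^{26}).
$$
So $N_2=o(h^{26})=o(s^2)$ and $N_1=O(h^{17})=o(Ls)$. Only the $f^\perp$-component of $N_1$ can survive the rescaling.

The vector $f$ is parallel to $\cA_1\big(a_1v-b_1(c_1v)/e_1\big)$. In computing the $f^\perp$-component we may therefore replace $b_1/e_1$ by $a_1v/(c_1v)$:
$$
\det(f,N_1)=\det\Big(f,\ \cA_1\Big(q-d\,\frac{a_1v}{c_1v}\Big)\Big)\,y^2+o(h^{26}).
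$$
The line spanned by $\cA_1^{-1}f$ tends to the line spanned by $b$. By (\ref{gen}), the coefficient of $y^2$ is then exactly of order $h^4$. Hence this term is of order $h^{26}\asymp s^2$.

The computation of Step 1 now shows that the rescaled return map converges to
\begin{equation}\label{lim2}
\bar X=BY+\kappa Z^2,\qquad\bar Y=Z,\qquad\bar Z=M_0+X+M_0'Y-Z^2 .
\end{equation}
Here $B=\exp(11\zeta^*)$, as in (\ref{prod}), and $\kappa=\kappa_0/w^2$ with $\kappa_0\ne0$ independent of $w$.

Adding $\pi$ to $\omega$ reverses the limit of $\cA_1/h^4$. If we also choose $p_0$ again so that $\hat v$ is nearly unchanged, the sign of $\kappa_0$ is reversed. So $\kappa$ takes all nonzero values. Finally, the substitution $X=Bx+\kappa y^2$, $Y=y$, $Z=z$ turns (\ref{lim2}) into an arbitrary map of $\cQ$. Item 2 is proved.

\section{Proof of Lemma~\ref{L2}}\label{s4}

\subsection{Secondary tangencies}

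The next lemma converts independent ratios of homoclinic coordinates into additional tangencies. We use the following observation twice. A smooth map of a ball that is $C^0$-close to the identity has an image with nonempty interior. By Sard's theorem, it therefore has a regular point.

\begin{lm}\label{L4}
Let $P$ have $N\ge1$ folds, with $\mu_1,\dots,\mu_N,\varphi,J$ independent. Let
$$
{\cal Z}=\{\mu_1=\dots=\mu_N=0,\ \varphi=\varphi^*,\ J=1\}
$$
be nonempty and of dimension $l\ge0$, where $\varphi^*/\pi$ is irrational. Let $y^-_0,\dots,y^-_l$ be the coordinates on $W^u(P)$ of some points of the $N$ tangent orbits. Suppose that the functions $h_i=\ln|y^-_i/y^-_0|$, $1\le i\le l$, are local coordinates at some point of $\cal Z$. Then the family has rank $N+l$.
\end{lm}

{\em Proof.} We keep $\varphi=\varphi^*$ and $J=1$ throughout.

{\em Transverse orbits.} Consider one fold $T$. Take a large $k$ such that $d\,cR_{k\varphi}x^+$ is negative and bounded away from zero. Put $\mu=\gamma^{-k}\hat\mu$, with $\hat\mu$ bounded.

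A point $(x_0,y_0)$ near $(x^+,0)$ is taken into $W^s_{loc}$ by $TT_0^k$ if $y_k=y^-+\lambda^{k/2}\theta$, where
$$
d\theta^2+cR_{k\varphi}x_0+o(1)=0 .
$$
This equation has two simple roots. By (\ref{cross}), $W^s(P)$ therefore contains two disjoint graphs $y=\gamma^{-k}(y^-+o(1))$ over a fixed neighbourhood of $x^+$. The $o(1)$ term is exponentially small, together with its derivatives in $x$ and in the parameters.

The height of the curve $T(W^u_{loc})$ over either graph has a nondegenerate critical point. The critical value is $\gamma^{-k}(\hat\mu-y^-+o(1))$. Make it vanish for the lower graph if $d>0$, and for the upper graph if $d<0$. This gives a new quadratic tangency. At the same time the curve crosses the other graph transversely, at points with $t=o(1)$.

Do this for all $N$ folds. We get $N$ new tangencies with independent splitting parameters. Their common locus is again parametrized by $(h_1,\dots,h_l)$. On it there are transverse homoclinic points with coordinates $y_i^-+o(1)$. By the observation above, the logarithms of their ratios are local coordinates at some point.

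So we may assume that the points $y_i^-$ belong to transverse orbits $\Gamma_i$. This finishes the case $l=0$.

{\em New tangencies.} Let $T$ be the first of the new folds. Write $cR_\omega x^+_{\Gamma_0}=C\cos(\omega+\chi)$, where $C>0$ and $\chi$ depend smoothly on the parameters. By (\ref{cross}), for large $j$ the manifolds $W^u(P)$ and $W^s(P)$ contain, respectively, a curve and a surface
$$
x=\lambda^{2j}\big(R_{2j\varphi}x^+_{\Gamma_0}+o(1)\big),\qquad y=\gamma^{-j-j_0}\big(y_i^-+o(1)\big).
$$
Since $\lambda^2\gamma=1$, the height of the $T$-image of the curve over the surface has the nondegenerate critical value
$$
\mu_1+\gamma^{-j}\big(C\cos(2j\varphi^*+\chi)-\gamma^{-j_0}y_i^-+o(1)\big).
$$
Here $o(1)$ is meant in $C^1$ with respect to the parameters.

Fix a large $j_0$. For $0\le i\le l$, choose $\omega_i$ so that $C\cos(\omega_i+\chi)-\gamma^{-j_0}y^-_i$ vanishes at the chosen point of $\cal Z$. At that point, its differential on $\cal Z$ is a nonzero multiple of
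$$
\Theta_i={\rm d}\ln|C\gamma^{j_0}/y^-_0|-\tan(\omega_i+\chi)\,{\rm d}\chi-{\rm d}h_i,\qquad h_0=0 .
$$
In the basis ${\rm d}h_i$, the differences $\Theta_i-\Theta_0$ have the matrix $-(I+Q)$, where $Q$ has rank at most one. Thus $\det(I+Q)=1+{\rm tr}\,Q$. Reversing the signs of all the numbers $\omega_i+\chi$ replaces $Q$ by $-Q$. So we may assume that this determinant is nonzero.

Then some $l$ of the forms $\Theta_0,\dots,\Theta_l$ are independent. For each of them take a large $j$ with $2j\varphi^*$ close to $\omega_i$ modulo $2\pi$. The implicit function theorem gives a point of $\cal Z$ with $l$ further quadratic tangencies. Their splitting parameters are independent on $\cal Z$, so the family has rank $N+l$. \hfill$\Box$

\subsection{Proof of item 1 of Lemma~\ref{L2}}

For both items we describe orbits as sequences, in the spirit of the anti-integrable limit \cite{AA90}. Consider the equations
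\begin{equation}\label{rec}
u_j(1-u_j)=\alpha_ju_{j+1}+\beta_ju_{j-1}+\delta_ju_{j-2}+\kappa u_{j-1}^2,\qquad j\in\mathbb Z .
\end{equation}
The coefficients are $m$-periodic, and $\kappa=0$ unless $m=1$. If all $\alpha_j$ and $\delta_j$ are nonzero, then $m$ steps of (\ref{rec}) define a diffeomorphism of $\R^3$. It has the fixed point $P=0$ and the constant Jacobian $\prod_{j=1}^m(-\delta_j/\alpha_j)$. Put $u_j=\frac12+r_jz_j$, where $r_j\ne0$ is $m$-periodic and $r_{j+1}=r_j^2/\alpha_j$. This turns the diffeomorphism into a composition of maps (\ref{H}), with an additional $y^2$ term if $\kappa\ne0$.

To find homoclinic orbits, fix $n$ and put $u_n=t$. We shall solve all the equations except the $n$th, with $u_j\to0$ as $|j|\to\infty$. Let $\Phi_n(t)$ be the left side of the $n$th equation minus its right side.

The equations with $j<n$ give a piece of $W^u(P)$ parametrized by $t$. Those with $j>n$ give a piece of $W^s(P)$, as a graph of $u_{n+1}$ over $(u_{n-1},u_n)$. The height of the first piece over the second is $\Phi_n/\alpha_n$. So a nondegenerate maximum of $\Phi_n$ with value zero is a quadratic tangency, and $\max\Phi_n$ serves as its splitting parameter.

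Now let $m=1$, $\kappa=0$, $n=0$, and
$$
|\alpha|,|\delta|\le0.02,\qquad 0.23\le\beta\le0.27,\qquad0.4\le t\le0.6 .
$$
Solve the $j$th equation for $u_j$, taking the larger root for $j=-1$ and the smaller root otherwise. This defines an operator on the set of sequences that tend to zero and satisfy
$$
|u_j|\le0.04\ \ (j\le-2),\qquad|u_{-1}-1|\le0.04,\qquad|u_j|\le0.26\ \ (j\ge1).
$$
For $j<0$, the right side of (\ref{rec}) is at most $0.0324<0.04\cdot0.96$ in absolute value. For $j>0$, it is at most $0.188<0.26\cdot0.74$. So the set is invariant.

On this set $|1-2u_j|\ge0.92$ for $j<0$ and $|1-2u_j|\geq 0.48$ for $j>0$, while $|\alpha|+\beta+|\delta|\le0.31$. So the operator is a contraction. Its fixed point is analytic in $(t,\alpha,\beta,\delta)$.

Differentiate (\ref{rec}) and take suprema, first over $j<0$ and then over $j>0$. This gives the following upper bounds:
$$
\begin{array}{c|ccc}
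 &|\partial_tu_j|&|\partial_t^2u_j|&|\partial_\beta u_j|\\ \hline
j<0&0.02/0.61<0.04&2(0.04)^2/0.61<0.01&0.04/0.61<0.07\\
j>0&0.31/0.48<0.65&2(0.65)^2/0.17<5&0.6/0.17<4
\end{array}
$$
Write
$$
\Phi_0=t(1-t)-\beta-E,\qquad E=\alpha u_1+\beta(u_{-1}-1)+\delta u_{-2}.
$$
Then $|E|<0.017$, both $|\partial_tE|$ and $|\partial^2_tE|$ are less than $0.13$, and $|\partial_\beta E|<0.17$.

It follows that $\Phi_0$ has a unique maximum, which is nondegenerate and lies in $(0.4,0.6)$. The maximal value is positive at $\beta=0.23$, negative at $\beta=0.27$, and has a negative derivative in $\beta$. Hence there is an analytic surface $\beta=\beta(\alpha,\delta)$ of quadratic tangencies, and they split with nonzero speed.

Take the curve $\delta=-|\alpha|$ on this surface, with a fixed sign of $\alpha$. On it $B={\rm sign}\,\alpha$. The multipliers of $P$ are the roots of
$$
\alpha s^3-s^2+\beta s+\delta=0 .
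$$
By Rouch\'e's theorem, exactly two of them, $s_1$ and $s_2$, lie in the unit disc. For $|\alpha|=0.02$ and real $s\in[-1,1]$, the polynomial is at most $-0.98s^2+0.27|s|-0.02$, which is negative. So $s_{1,2}=\lambda\exp(\pm i\varphi)$ are not real when $|\alpha|$ is near $0.02$.

The function $(s_1+s_2)^2/(4s_1s_2)$ is analytic for $0<|\alpha|\le0.02$. It is unbounded as $\alpha\to0$, and it equals $\cos^2\varphi$ near $|\alpha|=0.02$. Hence $\varphi$ is not constant. Choose $\alpha$ such that $d\varphi/d\alpha\ne0$ and $\varphi/\pi$ is irrational.

Since $(\alpha,B)$ are coordinates on the tangency surface, the splitting parameter, $\varphi$ and $B$ are independent at this point. The second iterate has angle $2\varphi$, Jacobian $B^2$ and a positive unstable multiplier. Lemma~\ref{L4} with $N=1$ and $l=0$ proves item 1.

\subsection{Proof of item 2 of Lemma~\ref{L2}}

We consider (\ref{rec}) near the following limit point:
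\begin{itemize}
\item for $\cQ$: $m=1$, $\alpha=\beta=\delta=0$ and $\kappa=1/4$;
\item for $\cH_m$, $m\geq 2$: all $\alpha_j=0$, all $\beta_j=1/4$, $\delta_1=-1/16$, and $\delta_j=0$ for $j\not\equiv1\pmod m$.
\end{itemize}
In both cases the system at the limit point is equivalent to
$$
u_j(1-u_j)=\tfrac14u_{j-1}^2\quad(j\equiv1),\qquad u_j(1-u_j)=\tfrac14u_{j-1}\quad(j\not\equiv1).
$$

{\em Tangencies.} For each $n$ this system has a solution with $u_j=0$ for $j<n-1$, $u_{n-1}=1$ and $u_n=1/2$. For $j>n$ we take the smaller roots, and they decrease to zero.

Linearize the equations with $j\ne n$ in the variables $u_j$, $j\ne n$. The resulting operator is lower triangular, with nonzero diagonal entries $1-2u_j$. As $|j|\to\infty$, its coefficients approach those of the recurrence $v_j=\beta_jv_{j-1}+\delta_jv_{j-2}$. Every solution of this recurrence vanishes after a bounded number of steps. For $m\ge 2$ this is because $\beta_0\beta_1+\delta_1=0$.

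On sequences tending to zero, our operator is therefore injective. It is also Fredholm of index zero: after adding the trivial equation for $u_n$, it is a compact perturbation of the invertible operator of that recurrence. So it is invertible. Hence $\Phi_n$ is defined and smooth for $t$ near $1/2$ and parameters near the limit point. When all $\alpha_j=0$,
$$
\Phi_n(t)=t(1-t)-\beta_n-\kappa .
$$

{\em The unstable direction.} Let all $\alpha_j$ be small and positive. The equations with numbers at most $j$ contain $u_{j+1}$ only through the product $\alpha_ju_{j+1}$. So their small solution has the form $u_j=W_j(\alpha_ju_{j+1})$. Here $W_j$ is smooth in its argument and in the parameters, $W_j(0)=0$, and $W_j'(0)=1+O(|\alpha|)$.

Put $\varrho_j=\alpha_jW_j'(0)$. The unstable multiplier of $P$ is $\gamma=1/(\varrho_1\cdots\varrho_m)$, and $\lim_{i\to\infty}\gamma^iu_{-im}$ is a linearizing coordinate on $W^u(P)$. Along the $n$th solution we have $u_{n-1}=1+O(|\alpha|)$ and
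$$
u_j=\varrho_ju_{j+1}\big(1+O(\alpha_ju_{j+1})\big),\qquad j\le n-2 .
$$
Its coordinate is therefore $y^-_n=\varrho_0\cdots\varrho_{n-2}\,(1+O(|\alpha|))$. This gives
\begin{equation}\label{mod}
\ln(y^-_{n+1}/y^-_n)=\ln\alpha_{n-1}+O(|\alpha|),\qquad n=1,\dots,m .
\end{equation}
Note that the solutions with $n=1$ and $n=m+1$ represent the same orbit.

{\em The stable directions.} Linearize (\ref{rec}) at zero. The solutions that decay as $j\to+\infty$ form a plane, which depends smoothly on the parameters up to $\alpha=0$. So the sum $\Sigma$ of the two stable multipliers is smooth. At $\alpha=0$ we have $\Sigma=\beta$ for $m=1$. For $m\ge2$, at $\alpha=0$ and with $\delta_j=0$ for $j\not\equiv1$, we have
$$
\Sigma=(\beta_0\beta_1+\delta_1)\,\beta_2\cdots\beta_{m-1}.
$$

We now prescribe the Jacobian $J$, close to $1$. For $m=1$ put $\delta=-J\alpha$. For $m\ge2$ put $\delta_0=J\alpha_0\alpha_1/\delta_1$, and $\delta_j=-\alpha_j$ for $j\not\equiv0,1$. Fix $\varphi^*\in(0,\pi)$ with $\varphi^*/\pi$ irrational. For $\varphi$ near $\varphi^*$ and small $\mu_n$, consider the equations
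$$
\max_t\Phi_n=\mu_n\quad(n=1,\dots,m),\qquad\Sigma=2\sqrt{J/\gamma}\,\cos\varphi .
$$
The unknowns are $(\kappa,\beta)$ for $m=1$, and $(\beta_1,\dots,\beta_m,\delta_1)$ for $m\ge2$.

At the limit point the left sides vanish and have a nondegenerate Jacobian matrix in these unknowns. As $\alpha\to0$, the last right side tends to zero together with its derivatives in the unknowns. So for small positive $\alpha_j$ the equations have a smooth solution.

We obtain a subfamily with independent parameters $(\alpha,\mu,\varphi,J)$. In it, $P$ is a saddle-focus with angle $\varphi$ and has $m$ folds with splitting parameters $\mu_1,\dots,\mu_m$. The manifold $\cal Z$ of Lemma~\ref{L4} has the coordinates $\ln\alpha_j$.

Restrict to the cube $\varepsilon\le\alpha_j\le2\varepsilon$, with $\varepsilon$ small. By (\ref{mod}), the functions $\ln(y^-_{n+1}/y^-_n)$ are uniformly close to the coordinates $\ln\alpha_{n-1}$ on this cube. So they are local coordinates at some point. Lemma~\ref{L4} with $N=l=m$ gives rank $2m$. This proves item 2, and with it Theorem~\ref{thH} and the Main Theorem.

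\begin{thebibliography}{99}

\bibitem{GOT14} S.V. Gonchenko, I.I. Ovsyannikov, J.C. Tatjer. Birth of discrete Lorenz attractors at the bifurcations of 3D maps with homoclinic tangencies to saddle points. \textit{Regul. Chaotic Dyn.}, 2014, vol. 19, pp. 495--505; arXiv:1412.0738.

\bibitem{GOST05} S.V. Gonchenko, I.I. Ovsyannikov, C. Sim\'o, D. Turaev. Three-dimensional H\'enon-like maps and wild Lorenz-like attractors. \textit{Int. J. Bifurc. Chaos}, 2005, vol. 15, pp. 3493--3508.

\bibitem{TS08} D.V. Turaev, L.P. Shilnikov. Pseudohyperbolicity and the problem on periodic perturbations of Lorenz-type attractors. \textit{Doklady Mathematics}, 2008, vol. 77, no. 1.

\bibitem{CTZ18} M.J. Capi\'nski, D. Turaev, P. Zgliczy\'nski. Computer assisted proof of the existence of the Lorenz attractor in the Shimizu--Morioka system. \textit{Nonlinearity}, 2018, vol. 31; arXiv:1711.10404.

\bibitem{KKST} E. Karatetskaia, A. Kazakov, K. Safonov, D. Turaev. Multi-winged Lorenz attractors due to bifurcations of a periodic orbit with multipliers $(-1,i,-i)$. arXiv:2408.06052.

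\bibitem{GMO06} S.V. Gonchenko, J.D. Meiss, I.I. Ovsyannikov. Chaotic dynamics of three-dimensional H\'enon maps that originate from a homoclinic bifurcation. \textit{Regul. Chaotic Dyn.}, 2006, vol. 11, pp. 191--212.

\bibitem{GO17} S.V. Gonchenko, I.I. Ovsyannikov. Homoclinic tangencies to resonant saddles and discrete Lorenz attractors. arXiv:1509.00264.

\bibitem{GST09} S.V. Gonchenko, L.P. Shilnikov, D.V. Turaev. On global bifurcations in three-dimensional diffeomorphisms leading to wild Lorenz-like attractors. \textit{Regul. Chaotic Dyn.}, 2009, vol. 14, pp. 137--147.

\bibitem{Ov21} I. Ovsyannikov. Global and local bifurcations, three-dimensional Henon maps and discrete Lorenz attractors. arXiv:2104.01262.

\bibitem{BD03} C. Bonatti, L.J. D\'\i az. On maximal transitive sets of generic diffeomorphisms. \textit{Publ. Math. IH\'ES}, 2003, vol. 96, pp. 171--197.

\bibitem{GTS07} S. Gonchenko, D. Turaev, L. Shilnikov. Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps. \textit{Nonlinearity}, 2007, vol. 20, pp. 241--275.

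\bibitem{T15} D. Turaev. Maps close to identity and universal maps in the Newhouse domain. \textit{Commun. Math. Phys.}, 2015, vol. 335, pp. 1235--1277; arXiv:1009.0858.

\bibitem{MT26} D. Mints, D. Turaev. High order tangencies, paratangencies, and universal dynamics. arXiv:2611.29561.

\bibitem{GM26} M. Garrido, P. Mart\'\i n. Universal dynamics in a family of celestial mechanics models. arXiv:2610.09966.

\bibitem{GST08} S.V. Gonchenko, L.P. Shilnikov, D.V. Turaev. On dynamical properties of multidimensional diffeomorphisms from Newhouse regions: I. \textit{Nonlinearity}, 2008, vol. 21, pp. 923--972.

\bibitem{E00} A. van den Essen. \textit{Polynomial Automorphisms and the Jacobian Conjecture}. Birkh\"auser, 2000.

\bibitem{Tu02} W. Tucker. A rigorous ODE solver and Smale's 14th problem. \textit{Found. Comput. Math.}, 2002, vol. 2, pp. 53--117.

\bibitem{P74} R.V. Plykin. Sources and sinks of A-diffeomorphisms of surfaces. \textit{Math. USSR Sbornik}, 1974, vol. 23, pp. 233--253.

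\bibitem{AA90} S. Aubry, G. Abramovici. Chaotic trajectories in the standard map. The concept of anti-integrability. \textit{Physica D}, 1990, vol. 43, pp. 199--219.

\end{thebibliography}
\end{document}
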